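\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\K{\mathcal K}
\def\cP{\mathcal P}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cJ{\mathcal J}
\def\ve{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Global internal controllability of KdV]{Global internal controllability of the Korteweg--de Vries equation on a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Korteweg--de Vries equation on $(0,L)$ with a control supported in an interval $(l_1,l_2)$ and with data of arbitrary size. We prove that it is globally controllable to the trajectories in every positive time if and only if $l_2=L$. In that case it is also globally exactly controllable in every positive time, which settles the same question for boundary controls. When $l_2<L$, all initial states can still be driven to zero in one common time. The minimal such time is positive, and it is of order $(L-l_2)^3$ when $L-l_2\le1$.
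\end{abstract}
\maketitle

\section{Introduction}

Long waves of small amplitude in a shallow channel are described by the Korteweg--de Vries (KdV) equation
\[
\K(u):=u_t+u_x+uu_x+u_{xxx}=0 .
\]
We study it on a bounded interval, with a force $f$ that acts only in a region $\omega=(l_1,l_2)$, where $0\le l_1<l_2\le L$:
\begin{equation}\label{S}
\left\{\begin{array}{ll}
u_t+u_x+uu_x+u_{xxx}=f &\text{in }(0,T)\times(0,L),\\
u(t,0)=u(t,L)=u_x(t,L)=0 &\text{in }(0,T),\\
u(0,x)=u_0(x) &\text{in }(0,L).
\end{array}\right.
\end{equation}
A solution with $f=0$ is called a \emph{free trajectory}. Our question is the following.

\smallskip
\noindent\emph{Can a state of arbitrary size be steered onto any free trajectory, or at least to zero, in a time prescribed in advance?}
\smallskip

The local theory is well developed. Boundary controls were studied in \cite{Rosier,CC,Rosier2,GG,CKN,NX}, among many other works; see the survey \cite{Cerpa}. For \eqref{S}, Capistrano-Filho, Pazoto and Rosier \cite[Theorem 1.1]{CPR} proved that a free trajectory $\bar u$ can be reached in any time and with any $\omega$, provided that $\|u_0-\bar u(0)\|_{L^2}$ is small. For $l_2=L$ they also proved the exact controllability between small states of a weighted space. Their first theorem was recently extended to moving domains in \cite{CG}, again for small perturbations.

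The global results known to us need either a long time or an additional control. In \cite{Rosier3} (boundary controls) and \cite{LRZ} (periodic domain), the control time depends on the size of the data. The same is true if one combines \cite{CPR} with the stabilization theorem of Pazoto \cite{Pazoto}. Chapouly \cite{Chapouly} obtained global controllability in small time by adding to the boundary controls a force $g(t)$ acting on the whole interval. Whether the three boundary controls suffice is stated as an open problem by Gagnon \cite{Gagnon}, who proved a Lagrangian controllability result by means of solitons.

Our first result removes the smallness assumption of \cite[Theorem 1.1]{CPR} when the control region touches the right endpoint.

\begin{theorem}\label{thmA}
Let $\omega=(l_1,L)$ and $T>0$. For every $u_0\in L^2(0,L)$ and every free trajectory $\bar u$ with $\bar u(0)\in L^2(0,L)$, there is $f\in L^2((0,T)\times\omega)$ such that the solution $u\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$ of \eqref{S} satisfies $u(T)=\bar u(T)$.
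\end{theorem}

The proof is in the spirit of Coron's return method \cite{Coron}. The control emits a wave of very high frequency, which crosses the interval and is absorbed in a boundary layer at $x=0$. The wave induces a mean flow, which plays the role of Chapouly's force $g(t)$. (The use of fast oscillations to generate new control directions is familiar from \cite{AS}.) In the frame of this flow, the endpoint $x=0$ becomes a wall moving with one third of the value of the solution on it. We solve this moving wall problem by Darboux transformations: large solitons carry the wall from one zero of a solution of the Lax pair to the next. The idea of using large solitons for transport in KdV control is due to Gagnon \cite{Gagnon}. The oscillating solutions are justified through the Miura map \cite{Miura}, which makes the stability estimate uniform in the frequency.

The same construction reaches arbitrary targets in the space used in \cite[Theorem 1.2]{CPR}.

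\begin{theorem}\label{thmB}
Let $\omega=(l_1,L)$ and $T>0$. Let $u_0,u_1\in L^2(0,L)$ with $\int_0^L u_1^2/(L-x)\,dx<\infty$. Then there is $f\in L^2(0,T;H^{-1}(0,L))$, vanishing in $(0,T)\times(0,l_1)$, such that \eqref{S} has a unique solution $u\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$, and $u(T)=u_1$.
\end{theorem}

This answers the question in \cite{Gagnon}, and no control at the left endpoint is needed. In the next statement the controls are the traces of $u$ and $u_x$ at $x=L$.

\begin{corollary}\label{corB}
For all $L,T>0$ and $u_0,u_1\in L^2(0,L)$, there is $u\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$ with $\K(u)=0$, $u(\cdot,0)=0$, $u(0,\cdot)=u_0$ and $u(T,\cdot)=u_1$.
\end{corollary}

We now let $\omega$ be arbitrary. Denote by $T^*(L,\omega)\in[0,\infty]$ the infimum of the times $T$ such that every $u_0\in L^2(0,L)$ can be steered to $u(T)=0$ by some $f\in L^2((0,T)\times\omega)$.

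\begin{theorem}\label{thmC}
Let $\omega=(l_1,l_2)$ and $d=L-l_2>0$. Then
\begin{equation}\label{T0}
0<T_0(d):=\frac d{10}-\frac2d+\frac{12(d-\sin d)}{d^4}\le T^*(L,\omega)<\infty .
\end{equation}
Moreover, there is an absolute constant $C$ such that
\[
\frac{d^3}{500}\le T^*(L,\omega)\le Cd^3\qquad\text{if }d\le1 .
\]
\end{theorem}

Hence the smallness assumption in \cite[Theorem 1.1]{CPR} can be dropped for all $T>0$ \emph{if and only if} $l_2=L$.

The lower bound comes from an identity of Kato smoothing type \cite{Kato} for the square of a solution of the Lax pair. Related identities, for the diagonal Green's function on the line, appear in \cite{KV}. Obstructions for large data were known for the viscous Burgers equation \cite{FG,GI}, where they rest on parabolic arguments. For the upper bounds we use a damping whose gain is adapted to the size of the state. We do not determine the exact value of $T^*$, or its order for large $d$. For $l_2<L$, we also leave open whether every large free trajectory can be reached in a long time.

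Section 2 collects estimates for the KdV equation and the facts we need about the Lax pair. Theorems \ref{thmA} and \ref{thmB} are proved in Section 3, and Theorem \ref{thmC} in Section 4. Results of \cite{CPR} are numbered as in the arXiv version.

\section{Preliminary estimates}

We write $\|\cdot\|$ for the norm of $L^2(0,L)$, and $L^pH^s$ for $L^p(I;H^s(0,L))$ when the time interval $I$ is clear. We set
\[
Y=C(I;L^2(0,L))\cap L^2H^1,\qquad Z=C(I;H^1(0,L))\cap L^2H^2 .
\]
Smooth means $C^\infty$ up to the boundary.

\subsection{The linearized KdV equation}

Consider
\begin{equation}\label{lin}
w_t+w_{xxx}+(\xi w)_x=F,\qquad w(t,0)=w(t,L)=w_x(t,L)=0,\qquad w(0)=w_0 .
\end{equation}
A solution is a function $w\in Y\cap L^2H^1_0$ that satisfies the equation weakly, against smooth $\varphi$ with $\varphi(t,0)=\varphi_x(t,0)=\varphi(t,L)=0$. The following estimates are standard; see \cite{Rosier,BSZ} and \cite[Section 2]{GG}.

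\begin{proposition}\label{plin}
{\rm(i)} If $\|\xi\|_Y\le R$, $w_0\in L^2(0,L)$ and $F\in L^1L^2+L^2H^{-1}$, then \eqref{lin} has a unique solution, and
\[
\|w\|_Y\le C(L,T,R)\big(\|w_0\|+\|F\|_{L^1L^2+L^2H^{-1}}\big).
\]
{\rm(ii)} If $\xi=0$, $w_0\in H^1_0(0,L)$ and $F\in L^2L^2$, then $\|w\|_Z\le C(L,T)(\|w_0\|_{H^1}+\|F\|_{L^2L^2})$.
\end{proposition}

\subsection{The nonlinear equation}

For a smooth function $b(t,x)$, consider
\begin{equation}\label{nl}
w_t+w_{xxx}+(bw)_x+ww_x=F,\qquad w(t,0)=w(t,L)=w_x(t,L)=0,\qquad w(0)=w_0 .
\end{equation}

\begin{proposition}\label{pnl}
Let $w_0\in L^2(0,L)$ and $F\in L^2L^2$.

{\rm(i)} Problem \eqref{nl} has a unique solution $w\in Y$. It depends continuously on $(w_0,F)$, and
\begin{equation}\label{energy}
\|w(t)\|\le\big(\|w_0\|+\|F\|_{L^1L^2}\big)\exp\big(\tfrac12\|b_x\|_{L^1L^\infty}\big).
\end{equation}

{\rm(ii)} If $w_0\in H_0^1(0,L)$, then $w\in Z$.

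{\rm(iii)} If $F$ is smooth, then $w$ is smooth in $(0,T]\times[0,L]$.
\end{proposition}

\begin{proof}
Part (i) is classical. It follows from Proposition \ref{plin}, a contraction argument, and the multipliers $w$ and $xw$.

(ii) Since $w\in L^2L^\infty$, on short time intervals the map $v\mapsto(b+w)v_x+b_xv$ has small norm from $Z$ to $L^2L^2$, and from $Y$ to $L^1L^2$. So the linear problem $v_t+v_{xxx}+(b+w)v_x+b_xv=F$ has a solution in $Z$, and this solution coincides with $w$.

(iii) Assume that $w,\dots,\partial_t^jw$ belong to $Y$ on $[t_0,T]$ for every $t_0>0$. Let $v=\partial_t^jw$ and $D=v(\cdot+s)-v$ for small $s>0$. Products of two elements of $Y$ lie in $L^2L^2$. Hence, on $[t_0,T-s]$, $D$ solves an equation \eqref{lin} with $\xi$ bounded in $Y$ and with a source that is $O(s)$ in $L^2H^{-1}$. Also $\|D\|_{L^2H^{-2}}=O(s)$, because $v_t\in L^2H^{-2}$. With $\zeta=t-t_0$, Proposition \ref{plin} and interpolation give
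\[
\|\zeta^3D\|_Y\le C\|\zeta^2D\|_{L^2L^2}+Cs\le C\|\zeta^3D\|_{L^2H^1}^{2/3}\,s^{1/3}+Cs .
\]
Thus $\|\zeta^3D\|_Y=O(s)$, and $v_t\in L^\infty L^2\cap L^2H^1_0$ away from $t_0$. As $v_t$ solves the differentiated equation, it belongs to $Y$ there. By induction all the time derivatives of $w$ lie in $Y$ for $t>0$, and the equation gives the regularity in $x$.
\end{proof}

We shall often glue solutions. If $u^1,u^2\in Z$ satisfy $\K(u^i)\in L^2L^2$ and $\chi\in C^\infty([0,L])$, then
\begin{equation}\label{glue}
u=\chi u^1+(1-\chi)u^2\in Z\qquad\text{and}\qquad\K(u)\in L^2L^2 ,
\end{equation}
since the commutators contain at most two derivatives in $x$.

\subsection{Local controllability}

We use the local theorem of \cite{CPR} in the uniform form that its proof gives.

\begin{proposition}[\cite{CPR}]\label{ploc}
Given $L$, $\omega$, $T$ and $R$, there is $\delta>0$ with the following property. If $\|\xi\|_Y\le R$ and $\|w_0\|\le\delta$, then for some $f\in L^2((0,T)\times\omega)$ the problem
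\[
w_t+w_{xxx}+(\xi w)_x+ww_x=f,\qquad w(t,0)=w(t,L)=w_x(t,L)=0,\qquad w(0)=w_0
\]
has a solution $w\in Y$ with $w(T)=0$.
\end{proposition}

\begin{proof}
By \cite[Lemma 3.3]{CPR}, the solutions of the adjoint problem of \eqref{lin} satisfy
\[
\int_{T/3}^{2T/3}\|v\|^2dt\le C\int_0^T\!\!\int_\omega v^2\,dx\,dt ,
\]
where $C$ depends on the potential only through a bound for its norm in $Y$. By mollification in time, bounds in $L^\infty L^2\cap L^2H^1$ suffice. The multiplier $(1+L-x)v$ gives $\|v(0)\|\le C\|v(t)\|$, with the same dependence.

By duality, for every $z$ in the unit ball of $L^\infty L^2\cap L^2H^1\cap H^1H^{-2}$, problem \eqref{lin} with potential $\xi+z/2$ has a null control of norm at most $C\|w_0\|$. For small $\delta$ the controlled solution lies in the same ball, by Proposition \ref{plin}. Kakutani's theorem then applies exactly as in \cite[Section 3.2]{CPR}.
\end{proof}

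We also need the linear exact controllability theorem of the same paper.

\begin{proposition}[{\cite[Proposition 4.6 and Theorem 4.7]{CPR}}]\label{pex}
If $\int_0^Lu_1^2/(L-x)\,dx<\infty$, there is $F\in L^2H^{-1}$ such that the solution of \eqref{lin} with $\xi=1$ and $w_0=0$ satisfies $w(T)=u_1$.
\end{proposition}

\subsection{The Lax pair and the Miura map}

Let $M(t)$ be smooth, and let $v$ be a smooth solution, in a rectangle, of the KdV equation in a moving frame:
\begin{equation}\label{frame}
v_t+(1+v-M(t))v_x+v_{xxx}=0 .
\end{equation}
Then $p=-\frac v6-\frac14$ solves $p_t+p_{xxx}=(6p+\frac12+M)p_x$. For $\kappa\ge0$, the Lax pair \cite{Lax} is
\begin{equation}\label{lax}
\psi_{xx}=(p+\kappa^2)\psi,\qquad\psi_t=\big(2p+\tfrac12+M-4\kappa^2\big)\psi_x-p_x\psi .
\end{equation}
Suppose that $\psi$ solves the first equation, and let $D$ be the difference of the two sides of the second one. Differentiating, we find
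\begin{equation}\label{defect}
D_{xx}-(p+\kappa^2)D=\big(p_t+p_{xxx}-(6p+\tfrac12+M)p_x\big)\psi=0 .
\end{equation}
So \eqref{lax} has exactly one solution with given values of $(\psi,\psi_x)$ at one point.

Set $c=\frac12-6\kappa^2$, $\gamma=\kappa^2-\frac14$, and
\[
\cP(h)=h_t+h_{xxx}-2h_x^3-ch_x .
\]
If $\psi>0$ solves \eqref{lax}, then $h=\log\psi$ satisfies
\begin{equation}\label{ric}
v=-6(h_{xx}+h_x^2-\gamma),\qquad\cP(h)=Mh_x .
\end{equation}
Conversely, for any $h$ we have Miura's identity \cite{Miura}:
\begin{equation}\label{miura}
\K\big(-6(h_{xx}+h_x^2-\gamma)\big)=-6(\partial_x+2h_x)\partial_x\cP(h).
\end{equation}

\begin{lemma}\label{ljost}
Let $v$ be a smooth solution of \eqref{frame} in $[0,\tau]\times[x_0,x_1]$. For large $\kappa$, system \eqref{lax} has positive solutions $\psi_\pm$ such that $m_\pm=\partial_x\log\psi_\pm$ satisfy $m_\pm=\pm\kappa+O(\kappa^{-1})$ uniformly. Moreover $\partial_xm_\pm=O(\kappa^{-1})$ uniformly for $x_0+1\le x\le x_1-1$.
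\end{lemma}

\begin{proof}
Where $\psi\ne0$, the function $m=\psi_x/\psi$ satisfies
\begin{equation}\label{ric2}
m_x=p+\kappa^2-m^2,\qquad m_t=2p_xm+\big(2p+\tfrac12+M-4\kappa^2\big)m_x-p_{xx}.
\end{equation}
Let $r=m-\kappa$ and $K=1+\|p\|_\infty$. As long as $|r|\le K/\kappa$, we have
\[
r_x=-(2\kappa r-p)+O(\kappa^{-2}),\qquad r_t=4\kappa^2(2\kappa r-p)+O(\kappa).
\]
So the condition $|r|\le K/\kappa$ is preserved as $t$ decreases and as $x$ increases. We take for $\psi_+$ the solution with $(\psi,\psi_x)=(1,\kappa)$ at $(\tau,x_0)$. It cannot vanish, since $m$ stays bounded. Next, $r_x=O(1)$ and $(r_x)_x+2mr_x=p_x$, whence $r_x=O(\kappa^{-1}+e^{-\kappa(x-x_0)})$. The construction of $\psi_-$ is symmetric and starts from $(0,x_1)$.
\end{proof}

\section{Exact controllability results}

The heart of this section is the following statement, in which no condition is imposed at $x=L$.

\begin{theorem}\label{bridge}
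Let $a,a'\in L^2(0,L)$ and $\ve>0$. There are $\tau\in(0,\ve)$ and a function $B\in Z$ on $[0,\tau]$ such that
\[
\K(B)=0,\qquad B(t,0)=0,\qquad\|B(0)-a\|<\ve,\qquad\|B(\tau)-a'\|<\ve .
\]
\end{theorem}

We call \emph{moving wall solution} a smooth pair $(v,M)$ that solves \eqref{frame} in $[0,\tau]\times[0,L]$ and satisfies
\begin{equation}\label{wall}
v(t,0)=3M(t).
\end{equation}
We first connect $a$ to $a'$ approximately by such a solution. We then show that it can be imitated with a fixed wall.

\subsection{The moving wall problem}

Let $v$ be a smooth solution of $\K(v)=0$ in $[0,\tau]\times[-R,R]$. For $M=\kappa=0$, system \eqref{lax} reads
\begin{equation}\label{lax0}
\phi_{xx}+\Big(\frac v6+\frac14\Big)\phi=0,\qquad\phi_t+\frac v3\phi_x=\frac{v_x}6\phi .
\end{equation}
The zeros in $x$ of a nontrivial solution $\phi$ are simple, and they move according to $z'=v(t,z)/3$.

We say that $v$ \emph{carries} the smooth curves $z_0<\dots<z_n$ if two conditions hold:
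\begin{itemize}
\item there is a nontrivial solution $\phi$ of \eqref{lax0} such that, for each $t\in[0,\tau]$, the points $z_j(t)$ are consecutive zeros of $\phi(t,\cdot)$;
\item $v(t,z_j(t))>0$ for all $t$ and $j$.
\end{itemize}

\begin{lemma}\label{ldarboux}
Assume that $v$ carries curves $z_0<\dots<z_n$ lying in $|x|<R-1$, with $n\ge1$. For every $\eta>0$ there is a smooth solution $\tilde v$ of $\K(\tilde v)=0$ in $[0,\tau]\times[-R+1,R-1]$ that carries curves $\tilde z_0<\dots<\tilde z_{n-1}$ such that $z_j<\tilde z_j<z_{j+1}$ and
\[
|\tilde z_j(0)-z_j(0)|<\eta,\qquad|\tilde z_j(\tau)-z_{j+1}(\tau)|<\eta,\qquad|\tilde v-v|<\eta\ \text{ for }t\in\{0,\tau\}.
\]
\end{lemma}

\begin{proof}
Take $\psi_\pm$ from Lemma \ref{ljost}, and let $\Theta=\frac12\log(\psi_+/\psi_-)$. We multiply $\psi_+$ by a constant so that $\Theta(\tau/2,0)=0$. By \eqref{lax},
\[
\Theta_x=\kappa+O(\kappa^{-1}),\qquad\Theta_t=\big(2p+\tfrac12-4\kappa^2\big)\Theta_x=-4\kappa^3+O(\kappa).
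\]
So, for large $\kappa$, we have $\Theta\ge\tau\kappa^3$ at $t=0$ and $\Theta\le-\tau\kappa^3$ at $t=\tau$. Let $h=\log(\psi_++\psi_-)$ and
\[
m=h_x=\frac{1+\tanh\Theta}2\,m_++\frac{1-\tanh\Theta}2\,m_- .
\]
For $|x|\le R-1$, Lemma \ref{ljost} gives
\begin{equation}\label{kink}
m=\kappa\tanh\Theta+O(\kappa^{-1}),\qquad m_x=\Theta_x^2\sech^2\Theta+O(\kappa^{-1}).
\end{equation}

We perform the Darboux transformation (see \cite{MS})
\[
\tilde v=v+12m_x,\qquad\tilde\phi=\phi_x-m\phi .
\]
Since $\cP(-h)=0$, identity \eqref{miura} gives $\K(\tilde v)=0$. From \eqref{ric2} we get $\tilde\phi_x=-m\tilde\phi-\kappa^2\phi$, and then that $\tilde\phi$ solves \eqref{lax0} with $\tilde v$ in place of $v$. By \eqref{kink}, $\tilde v-v\to0$ uniformly at $t=0$ and $t=\tau$ as $\kappa\to\infty$.

The function $\tilde\phi$ does not vanish on the curves $z_j$. Between $z_j(t)$ and $z_{j+1}(t)$, the function $G=m-\phi_x/\phi$ goes from $-\infty$ to $+\infty$, and $G_x=\kappa^2$ wherever $G=0$. Hence $\tilde\phi$ has exactly one zero $\tilde z_j(t)$ there. These zeros are consecutive, and they are smooth in $t$.

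Consider a point $(t,\tilde z_j(t))$. If $|\tanh\Theta|\le\frac12$ at this point, then $\tilde v\ge v+8\kappa^2>0$. Otherwise $|\phi_x/\phi|=|m|\ge\kappa/3$. As $\phi$ does not depend on $\kappa$, the point is then at distance $o(1)$ from $z_j(t)$ if $\Theta>0$, and from $z_{j+1}(t)$ if $\Theta<0$, uniformly in $t$. Since $v>0$ on these curves and $\tilde v\ge v-O(\kappa^{-1})$, we again have $\tilde v>0$. The same alternative, at $t=0$ and $t=\tau$, locates the endpoints of $\tilde z_j$.
\end{proof}

\begin{proposition}\label{pwall}
Let $a,a'\in L^2(0,L)$ and $\ve>0$. There are $\tau\in(0,\ve)$, a real function $A\in C_c^\infty(0,\tau)$, and a moving wall solution $(v,M)$ with $M=12A^2$, such that $\|v(0)-a\|<\ve$ and $\|v(\tau)-a'\|<\ve$.
\end{proposition}

\begin{proof}
We may assume that $a,a'\in C_c^\infty(0,L)$, and we extend both by zero.

\medskip\noindent{\sc Step 1. A profile containing both states.}
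Let $\phi$ solve $\phi''+(a/6+1/4)\phi=0$ with $\phi(0)=0$ and $\phi'(0)=1$. It has a zero $s>L$. On $[0,s]$, $\phi$ is unchanged if we replace $a$ by $V_0=a+a'(\cdot-s)$. Let $0=s_0<\dots<s_n=s$ be its zeros there. Pick $K>\|V_0\|_\infty$ and $\rho\in C_c^\infty(-2,2)$ with $\rho=1$ on $[-1,1]$, and set
\[
V=V_0+K\sum_{j=0}^n\rho\Big(\frac{x-s_j}\eta\Big).
\]
We have $\phi=O(\eta)$ on the support of $V-V_0$, which has measure $O(\eta)$. By variation of constants, replacing $V_0$ by $V$ changes $\phi$ by $O(\eta^2)$ in $C^1([0,s+1])$. Its first nonnegative zeros become $s_0'=0$ and $s_j'=s_j+O(\eta^2)$. So $V(s_j')>0$ for small $\eta$. Moreover $V\to a$ and $V(s_n'+\cdot)\to a'$ in $L^2(0,L)$ as $\eta\to0$. We fix a small $\eta$.

\medskip\noindent{\sc Step 2. A solution with $M>0$.}
Let $v^0$ be the smooth solution of the KdV equation on the line with initial datum $V$ \cite{BS}. If $\tau$ is small, $v^0$ carries curves $z_0<\dots<z_n$ issued from the points $s_j'$, and $v^0(\tau,z_n(\tau)+\cdot)$ is close to $a'$ in $L^2(0,L)$.

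We apply Lemma \ref{ldarboux} $n$ times, starting from a large rectangle. This gives a solution $v^n$ that carries one curve $z$. The points $z(0)$ and $z(\tau)$ are as close as we wish to $0$ and $z_n(\tau)$, and $v^n$ is as close as we wish to $v^0$, uniformly in $x$, at $t=0$ and $t=\tau$. Then
\[
v(t,x)=v^n(t,z(t)+x),\qquad M(t)=z'(t)=\tfrac13v(t,0)>0
\]
is a moving wall solution with $\|v(0)-a\|<\ve/2$ and $\|v(\tau)-a'\|<\ve/2$. It is fixed from now on.

\medskip\noindent{\sc Step 3. Starting and stopping the wall.}
For a new small parameter $\eta$, pick $\zeta\in C_c^\infty(0,\tau)$ with $0\le\zeta\le1$, $\zeta=1$ on $[\eta,\tau-\eta]$ and $|\zeta'|\le C/\eta$. Set $\tilde M=\zeta^2M=12A^2$, where $A=\zeta\sqrt{M/12}$. For $0<\sigma<L/2$, let
\[
v^*=v+3(\tilde M-M)\rho(x/\sigma),\qquad b=1+v^*-\tilde M,\qquad F=-(v^*_t+bv^*_x+v^*_{xxx}).
\]
The function $\tilde M-M$ is bounded, with bounded total variation, uniformly in $\eta$. It is supported in a set of measure at most $2\eta$. Hence
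\[
\|F\|_{L^1L^2}\le C\sigma^{1/2}+C_\sigma\eta,\qquad\|b_x\|_{L^1L^\infty}\le C+C_\sigma\eta .
\]
Let $w$ solve \eqref{nl} with these $b$ and $F$, and with $w_0=0$. By \eqref{energy}, $\tilde v=v^*+w$ is as close as we wish to $v$ in $L^\infty L^2$, if we choose first $\sigma$ and then $\eta$ small. The pair $(\tilde v,\tilde M)$ satisfies \eqref{frame} and \eqref{wall}, and it is smooth for $t>0$ by Proposition \ref{pnl}. We restrict it to $[t_0,\tau]$, with $t_0>0$ small and to the left of the support of $\zeta$, and we shift the time.
\end{proof}

\subsection{A linear problem with a Robin condition}

By \eqref{miura}, Theorem \ref{bridge} reduces to finding suitable solutions of
\begin{equation}\label{hpb}
\cP(h)=0,\qquad\cB(h):=(h_{xx}+h_x^2)|_{x=0}-\gamma=0 .
\end{equation}
The linearizations of \eqref{hpb} have the form
\begin{equation}\label{robin}
\left\{\begin{array}{ll}
g_t+g_{xxx}-b(t,x)g_x=F&\text{in }(0,\tau)\times(0,L),\\
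g_{xx}(t,0)+e(t)g_x(t,0)=r(t),\quad g(t,L)=g_x(t,L)=0&\text{in }(0,\tau),\\
g(0,x)=0&\text{in }(0,L).
\end{array}\right.
\end{equation}
The point of the next lemma is that no derivative of $b$ in $x$ is involved. We set
\[
|g|_0=\|g\|_Y+\|g_x(\cdot,0)\|_{L^2(0,\tau)},\qquad|g|_1=|g|_0+|g_t|_0+\|g\|_{L^\infty H^3}.
\]

\begin{lemma}\label{lrobin}
Let $b,e,F,r$ be smooth, and assume that $F$ and $r$ vanish for $t\le t_0$, where $t_0>0$. Then \eqref{robin} has a unique smooth solution, and it vanishes for $t\le t_0$. If $|b|,|e|\le K$ and $|b_t|,|e'|\le K\Lambda$ with $\Lambda\ge1$, then
\begin{equation}\label{robest}
|g|_1\le C(K,L,\tau)\,\Lambda\,\big(\|F\|_{H^1(0,\tau;L^2)}+\|r\|_{H^1(0,\tau)}\big).
\end{equation}
\end{lemma}

\begin{proof}
Multiplying the equation by $2(1+x)g$ gives
\begin{multline}\label{robid}
\frac d{dt}\int_0^L(1+x)g^2dx+3\|g_x\|^2+g_x(t,0)^2\\
=2g(t,0)\big(r-(1+e)g_x(t,0)\big)+2\int_0^L(1+x)g\,(bg_x+F)\,dx .
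\end{multline}
Since $g(t,0)^2\le2\|g\|\|g_x\|$, Gronwall's lemma yields $|g|_0\le C(\|F\|_{L^2L^2}+\|r\|_{L^2})$, and hence uniqueness. We apply this bound to $g_t$, whose data are $F_t+b_tg_x$ and $r'-e'g_x(\cdot,0)$. We then bound $g_{xxx}$ from the equation. This proves \eqref{robest}.

For the existence, assume first that $b=e=0$. The operator $-\partial_x^3$ with the conditions $g_{xx}(0)=g(L)=g_x(L)=0$ is dissipative and invertible in $L^2(0,L)$, so it generates a semigroup. After subtracting $r(t)(x-L)^2/2$, Duhamel's formula gives a smooth solution. For large $\sigma$, \eqref{robid} shows that this solution satisfies
\[
\|e^{-\sigma t}g_x\|_{L^2L^2}+\|e^{-\sigma t}g_x(\cdot,0)\|_{L^2}\le C\sigma^{-1/4}\big(\|e^{-\sigma t}F\|_{L^2L^2}+\|e^{-\sigma t}r\|_{L^2}\big).
\]
The same bound holds for all the time derivatives.

In the general case we iterate, evaluating the terms $bg_x$ and $e(t)g_x(t,0)$ at the previous iterate. The iteration converges together with any given number of time derivatives, as we see by taking $\sigma$ large. The equation then shows that the limit is smooth.
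\end{proof}

\subsection{High frequency waves}

\begin{proposition}\label{pwkb}
Let $(v,M)$ be a moving wall solution on $[0,\tau]$ with $M=12A^2$, where $A\in C_c^\infty(0,\tau)$ is real. For large $k$ there is $B_k\in Z$ such that
\[
\K(B_k)=0,\qquad B_k(t,0)=0,\qquad B_k(0)=v(0),\qquad\|B_k(\tau)-v(\tau)\|=O(k^{-1}).
\]
\end{proposition}

\begin{proof}
Fix $\kappa$ so large that Lemma \ref{ljost} applies to $v$. Let $h^0=\log\psi_+$ and $m=h^0_x$. By \eqref{ric} and \eqref{wall},
\begin{equation}\label{h0}
\cP(h^0)=Mm,\qquad\cB(h^0)=-M/2 .
\end{equation}
We shall cancel both defects with a single wave. Let $J=[t_0,t_1]\subset(0,\tau)$ contain the support of $A$.

We introduce the fast variables $X=kx$ and $\theta=k^3t$. A \emph{profile} is a real-valued function of $(t,x,\theta,X)$ that is a finite sum of terms
\[
\alpha(t,x)\,X^le^{\nu X+in\theta}\qquad(\alpha\text{ smooth},\ l\in\mathbb N,\ n\in\mathbb Z),
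\]
each of one of the following types:
\begin{itemize}
\item \emph{mean}: $l=\nu=n=0$;
\item \emph{wave}: $l=0$ and $\nu=in\ne0$;
\item \emph{layer}: $\operatorname{Re}\nu<0$.
\end{itemize}
Profiles are bounded for $X\ge0$, and they form an algebra that is stable under differentiation. Let $\cM$ be the space of mean profiles that vanish for $t\le t_0$. Let $\cO$ be the space of profiles that have no mean term and vanish for $t\notin J$.

We let $\cP$ and $\cB$ act on polynomials in $k^{-1}$ with profile coefficients, replacing $\partial_t$ by $\partial_t+k^3\partial_\theta$ and $\partial_x$ by $\partial_x+k\partial_X$. For $n\neq0$, let $\mu_n$ be the unique root of $\mu^3=-in$ with negative real part. In particular $\mu_1=e^{-5i\pi/6}$.

\medskip\noindent{\sc Step 1. The leading term.}
Set
\[
\Phi=2A(t)\operatorname{Re}\big[e^{i\theta}\big(e^{iX}+\mu_1^{-2}e^{\mu_1X}\big)\big],\qquad H^0=h^0+k^{-1}\Phi .
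\]
Then $(\partial_\theta+\partial_X^3)\Phi=0$, and $\Phi_{XX}=0$ at $X=0$. By \eqref{h0},
\begin{align*}
\cP(H^0)&=Mm-(6m^2+c)\Phi_X-6m\Phi_X^2-2\Phi_X^3+k^{-1}\Phi_t,\\
\cB(H^0)&=-M/2+(2m\Phi_X+\Phi_X^2)|_{x=X=0}.
\end{align*}
The mean terms of $\Phi_X$, $\Phi_X^2$ and $\Phi_X^3$ are $0$, $2A^2$ and $0$. Since $M=12A^2$, $\cP(H^0)$ has no mean term. At $X=0$ we have $\Phi_X=2A\operatorname{Re}[e^{i\theta}(i+\mu_1^{-1})]$, and $|i+\mu_1^{-1}|^2=3$. So the average of $\Phi_X^2|_{X=0}$ in $\theta$ is $6A^2=M/2$, and $\cB(H^0)$ has zero average. It is this computation that dictates the factor $3$ in \eqref{wall}.

\medskip\noindent{\sc Step 2. Correctors.}

\noindent{\sc Claim.} For each $j\ge0$ there is $H^j$ with the following two properties. The difference $H^j-H^0$ is a finite sum of terms in $k^{-i}\cM$ with $i\ge1$ and in $k^{-i}\cO$ with $i\ge2$. The expressions $\cP(H^j)$ and $\cB(H^j)$ contain only powers $k^{-i}$ with $i\ge j$.

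The case $j=0$ is Step 1. Assume that $H^j$ is known, and let $P$ and $r$ be the coefficients of $k^{-j}$ in $\cP(H^j)$ and $\cB(H^j)$. For $t\notin J$ the function $H^j$ has only mean terms, and for $t\le t_0$ it equals $h^0$. Therefore $P\in\cM+\cO$. Likewise $r$ is a trigonometric polynomial in $\theta$, which vanishes for $t\le t_0$ and does not depend on $\theta$ for $t\notin J$. Note also that $(\partial_x+k\partial_X)H^j=m+\Phi_X+O(k^{-1})$. We make three successive corrections, none of which creates a power of $k$ larger than $k^{-j}$.

(a) If $j\ge1$, adding $k^{-j}g$ with $g\in\cM$ changes $P$ and $r$ by
\[
g_t+g_{xxx}-\big(6(m+\Phi_X)^2+c\big)g_x\qquad\text{and}\qquad\big(g_{xx}+2(m+\Phi_X)g_x\big)|_{x=X=0}.
\]
The mean term of the first expression is $g_t+g_{xxx}-(6m^2+M+c)g_x$. The average of the second is $(g_{xx}+2mg_x)|_{x=0}$. By Lemma \ref{lrobin} we can choose $g$ so that the new $P$ lies in $\cO$ and the new $r$ has zero average. For $j=0$ this already holds, by Step 1.

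(b) We remove the terms of $P$. For a wave $\alpha e^{in(X+\theta)}$ with $n=\pm1$, we add
\[
\frac{k^{-j-2}}3\Big(\int_0^x\alpha(t,y)\,dy\Big)e^{in(X+\theta)} .
\]
This term is annihilated by $\partial_\theta+\partial_X^3$, and the operator $3k^2\partial_X^2\partial_x$ maps it to $-k^{-j}\alpha e^{in(X+\theta)}$. It does not change $r$, because its amplitude vanishes at $x=0$.

Let $P'$ be the sum of the other terms of $P$. The operator $\partial_\theta+\partial_X^3$ multiplies a wave with $|n|\ge2$ by $i(n-n^3)\ne0$. It also maps the space of functions $Q(X)e^{\nu X+in\theta}$, with $Q$ a polynomial, onto itself. So $(\partial_\theta+\partial_X^3)S=-P'$ for some $S\in\cO$. We add $k^{-j-3}S$, which does not change $r$ either. Now $P=0$.

(c) Write $r=\sum_{n\ne0}r_n(t)e^{in\theta}$, where the $r_n$ are supported in $J$. We add
\[
-k^{-j-2}\sum_{n\ne0}\mu_n^{-2}r_n(t)e^{\mu_nX+in\theta}.
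\]
This cancels $r$. It does not change $P$, since it is independent of the slow variable $x$ and is annihilated by $\partial_\theta+\partial_X^3$.

In (b) and (c), the corrections change $(\partial_x+k\partial_X)H^j$ by $O(k^{-j-1})$, so the nonlinear terms do not contribute at order $k^{-j}$. All the corrections can be taken real. The resulting function is $H^{j+1}$, and the Claim is proved.

\medskip\noindent{\sc Step 3. An exact solution.}
Let $h^*(t,x)=H^{14}(t,x,k^3t,kx)$. Uniformly in $(t,x)$, we have $h^*_x=O(1)$ and $h^*_{xt}=O(k^3)$. The residuals $\cP(h^*)$ and $\cB(h^*)$ vanish for $t\le t_0$, and they are $O(k^{-11})$ together with their first time derivatives. The function $h=h^*+g$ solves \eqref{hpb} if $g$ solves \eqref{robin} with
\begin{gather*}
b=6(h_x^*)^2+c,\qquad e=2h_x^*(t,0),\\
F=-\cP(h^*)+6h_x^*g_x^2+2g_x^3,\qquad r=-\cB(h^*)-g_x(t,0)^2 .
\end{gather*}
Let $\Gamma(g)$ be the solution of \eqref{robin} with these data, for smooth $g$ vanishing for $t\le t_0$. Lemma \ref{lrobin} applies with $K$ independent of $k$ and with $\Lambda=k^3$. Since $\|g_x\|_{L^\infty L^\infty}\le C|g|_1$, we obtain
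\[
|\Gamma(0)|_1\le Ck^{-8},\qquad|\Gamma(g)-\Gamma(g')|_1\le Ck^6\big(|g|_1+|g'|_1\big)|g-g'|_1
\]
whenever $|g|_1,|g'|_1\le1$. For large $k$, $\Gamma$ is therefore a contraction of the ball $|g|_1\le k^{-7}$. The iterates starting from $0$ converge to a solution $g\in C([0,\tau];H^3)$ with $g_t\in Y$. By the equation, $g\in L^2H^4$.

Set $B_k=-6(h_{xx}+h_x^2-\gamma)\in Z$. Identity \eqref{miura} extends by density to this regularity, so $\K(B_k)=0$. Also $B_k(t,0)=-6\cB(h)=0$. Finally $h(0)=h^0(0)$. Since $\tau\notin J$, only mean terms are present at $t=\tau$, and $h(\tau)=h^0(\tau)+O(k^{-1})$ in $H^3(0,L)$. We conclude with \eqref{ric}.
\end{proof}

Theorem \ref{bridge} follows from Propositions \ref{pwall} and \ref{pwkb}.

\subsection{Proof of Theorem \ref{thmA}}

We prove a slightly more general statement. Theorem \ref{thmA} is the case $\hat f=0$.

\begin{proposition}\label{ptraj}
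Let $\omega=(l_1,L)$. Let $\hat u\in Y$ solve \eqref{S}, with some initial state and with a force $\hat f\in L^2H^{-1}$. For every $u_0\in L^2(0,L)$ there are $t^*\in(0,T)$ and $f_0\in L^2((0,T)\times\omega)$ such that \eqref{S}, with $f=f_0+1_{\{t>t^*\}}\hat f$, has a solution $u\in Y$ with $u(T)=\hat u(T)$.
\end{proposition}

\begin{proof}
Let $t_1=T/4$ and $t_2=T/2$. Let $U$ be the free trajectory issued from $u_0$. It is smooth on $[t_1,t_2]$, and we set $a=U(t_2)$. Pick smooth functions $\chi$ and $\tilde\chi$ with values in $[0,1]$ that vanish near $L$, with $\chi=1$ on $[0,l_1]$ and $\tilde\chi=1$ on the support of $\chi$.

Given $\ve\in(0,T/4)$, pick $a'\in C_c^\infty(0,L)$ with $\|a'-\hat u(t_2)\|<\ve$. Let $B$ be given by Theorem \ref{bridge}, shifted to the interval $[t_2,t^*]$, where $t^*=t_2+\tau$. On $[t_1,t_2]$ we solve the backward problem
\[
\left\{\begin{array}{l}
w_t+w_{xxx}+((1+U)w)_x+ww_x=0,\\
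w(t,0)=w_x(t,0)=w(t,L)=0,\qquad w(t_2)=\tilde\chi\,(B(t_2)-a)\in H^1_0(0,L).
\end{array}\right.
\]
The change of variables $(t,x)\mapsto(t_2-t,L-x)$ turns it into \eqref{nl}. So $w\in Z$, and $\|w\|_Y\to0$ as $\ve\to0$. Define
\[
u'=\begin{cases}\chi(U+w)+(1-\chi)U&\text{on }[t_1,t_2],\\[2pt]
\chi B+(1-\chi)\big(a+\frac{t-t_2}\tau(a'-a)\big)&\text{on }[t_2,t^*].\end{cases}
\]
The two expressions agree at $t=t_2$, and $u'$ satisfies the boundary conditions of \eqref{S}. By \eqref{glue}, $\K(u')\in L^2L^2$, and $\K(u')=0$ for $x<l_1$. Thus $u'$ is a controlled solution. As $\ve\to0$, it stays bounded in $Y$ on $[t_1,t_2]$, and
\[
\|u'(t_1)-U(t_1)\|\to0,\qquad\|u'(t^*)-\hat u(t^*)\|\le2\ve+\|\hat u(t_2)-\hat u(t^*)\|\to0 .
\]

For small $\ve$ we can now build $u$. We take $u=U$ on $[0,t_1]$. On $[t_1,t_2]$ we drive $u-u'$ to zero by Proposition \ref{ploc}, with $\xi=1+u'$. We take $u=u'$ on $[t_2,t^*]$. On $[t^*,t^*+T/4]$ we drive $u-\hat u$ to zero by Proposition \ref{ploc}, with $\xi=1+\hat u$. After that we take $u=\hat u$. In both applications of Proposition \ref{ploc}, the radius $\delta$ is independent of $\ve$.
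\end{proof}

\subsection{Proof of Theorem \ref{thmB} and Corollary \ref{corB}}

Let $y\in Y$ be the linear solution given by Proposition \ref{pex}, so that $y(T)=u_1$. Let $z\in Y$ solve the backward problem
\[
\K(z)=0,\qquad z(t,0)=z_x(t,0)=z(t,L)=0,\qquad z(T)=u_1 .
\]
Pick a smooth $\chi$, equal to $1$ near $[0,l_1]$ and to $0$ near $L$, and set $\hat u=\chi z+(1-\chi)y$. Then $\hat u(T)=u_1$. The commutators with $\chi$ and the quadratic terms all lie in $L^2H^{-1}$. Using $\chi\varphi$ and $(1-\chi)\varphi$ as test functions for $z$ and $y$, we see that $\hat u$ solves \eqref{S} with a force $\hat f\in L^2H^{-1}$ that vanishes for $x<l_1$. Proposition \ref{ptraj} now gives Theorem \ref{thmB}. The solution is unique by Proposition \ref{plin}(i), applied to the difference of two solutions.

For Corollary \ref{corB}, we extend $u_0$ and $u_1$ by zero to $(0,L+2)$. We apply Theorem \ref{thmB} with $\omega=(L+1,L+2)$, and we restrict the solution to $(0,L)$. \qed

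\section{Null controllability results}

In this section $d=L-l_2>0$.

\subsection{An obstruction for large data}

For $a\in L^2(0,L)$, let $\psi_a$ solve
\[
\psi''+\Big(\frac a6+\frac14\Big)\psi=0,\qquad\psi(L)=0,\quad\psi'(L)=-1,
\]
and set
\[
\cJ(a)=\frac1{4d^4}\int_{l_2}^L(x-l_2)^4\,\psi_a(x)^2\,dx .
\]
The functional $\cJ$ is continuous on $L^2(0,L)$. No control can make it grow faster than time.

\begin{proposition}\label{pobs}
For all $u_0\in L^2(0,L)$ and $f\in L^2((0,T)\times\omega)$, the solution of \eqref{S} satisfies
\[
\cJ(u(T))\le\cJ(u_0)+T .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{pnl} we may assume that $f\in C_c^\infty((0,T)\times\omega)$, so that $u$ is smooth for $t>0$. Let $\psi(t,\cdot)=\psi_{u(t)}$ and $D=\psi_t+\frac u3\psi_x-\frac{u_x}6\psi$. Since $u=u_x=\psi=0$ and $\psi_x=-1$ at $x=L$, we have $D=D_x=0$ there. As $\K(u)=0$ for $x\ge l_2$, \eqref{defect} gives $D=0$ for $x\ge l_2$.

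Using $u\psi=-6\psi_{xx}-\frac32\psi$, we can eliminate $u$ from the relation $2\psi D=0$. We obtain
\[
(\psi^2)_t=\Big(6\psi_x^2-(\psi^2)_{xx}+\tfrac12\psi^2\Big)_x .
\]
The flux on the right equals $4$ at $x=L$. We multiply by $y^4$, where $y=x-l_2$, and integrate over $(l_2,L)$:
\begin{align*}
\frac d{dt}\int y^4\psi^2&=4d^4-24\int y^3\psi_x^2+24\int y\psi^2-2\int y^3\psi^2\\
&=4d^4-24\int y\,(y\psi_x+\psi)^2-2\int y^3\psi^2\ \le\ 4d^4 .
\end{align*}
The second equality uses $\int y^2(\psi^2)_x=-2\int y\psi^2$.
\end{proof}

The proof uses only the equation on $(l_2,L)$ and the two conditions at $x=L$. It therefore also applies, with $d=L$, to smooth solutions of the system with a Dirichlet control at $x=0$ studied in \cite{Rosier2,GG}.

\subsection{A bound independent of the initial state}

To prepare for a rescaling, we allow a drift $\beta\in[0,1]$. Consider the damped equation
\begin{equation}\label{damp}
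u_t+\beta u_x+uu_x+u_{xxx}=-K(1+\mu)1_\omega u,
\end{equation}
with the boundary and initial conditions of \eqref{S}. It is globally well posed in $Y$, by the same argument as in Proposition \ref{pnl}(i).

\begin{lemma}\label{ldamp}
There are constants $K$ and $C_0$, depending only on $L$ and $\omega$, such that for all $\beta\in[0,1]$ and $\mu>0$ the solutions of \eqref{damp} satisfy
\begin{equation}\label{decay}
\|u(t)\|^2\le4e^{-\mu t/4}\|u_0\|^2+C_0(\mu+\mu^2+\beta^2).
\end{equation}
\end{lemma}

\begin{proof}
Pick $\rho\in C^\infty([0,L])$ with $\rho(0)=\rho(L)=0$ and with $\rho'=1$ outside a compact subset of $\omega$. The function $\mu\rho$ imitates the sawtooth profile of the Burgers equation. Let $K=1+\|\rho'\|_\infty$, $\lambda=K(1+\mu)$, and $V=\frac12\|u-\mu\rho\|^2$.

We use the multipliers $u$ and $\rho$. This is justified by regarding the nonlinear and damping terms as a source in $L^1L^2$. We get
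\[
V'=-\tfrac12u_x(t,0)^2+\mu u_x(t,0)-\int_0^L\Big(\lambda1_\omega+\frac\mu2\rho'\Big)u^2-\mu\beta\int_0^L\rho'u+\mu\int_\omega(\lambda\rho-\rho''')u .
\]
The boundary terms add up to at most $\mu^2/2$. By the choice of $K$,
\[
\lambda1_\omega+\frac\mu2\rho'\ge\frac\lambda21_\omega+\frac\mu2 .
\]
The last two terms of $V'$ are bounded by $\frac\mu4\|u\|^2+C\mu\beta^2$ and by $\frac\lambda2\int_\omega u^2+C\mu^2(1+\mu)$, respectively. Since $V\le\|u\|^2+\mu^2\|\rho\|^2$, it follows that
\[
V'\le-\frac\mu4V+C\mu(\mu+\mu^2+\beta^2).
\]
We integrate this inequality and use $\|u\|^2\le4V+2\mu^2\|\rho\|^2$.
\end{proof}

\begin{corollary}\label{cuniv}
For every $\beta\in[0,1]$ and every $u_0\in L^2(0,L)$, some control in $L^2((0,34)\times\omega)$ steers the equation with drift $\beta$ from $u_0$ to a state with $\|u(34)\|^2\le4C_0$.
\end{corollary}

\begin{proof}
Let $\mu\ge1$. If $\|u_0\|^2\le16C_0\mu^2$, then \eqref{decay} gives $\|u(t)\|^2\le4C_0\mu^2=16C_0(\mu/2)^2$ at time $t=4\mu^{-1}\log64$. We use successively $\mu=2^n,2^{n-1},\dots,1$, with $n$ large. The total time is less than $8\log64<34$. We then switch off the control, and the norm does not increase.
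\end{proof}

\subsection{Proof of Theorem \ref{thmC}}\

\medskip\noindent{\sc Step 1. The lower bounds.}
We have $\psi_0=2\sin\frac{L-x}2$, so
\[
\cJ(0)=\frac1{d^4}\int_0^dy^4\sin^2\Big(\frac{d-y}2\Big)dy=T_0(d)>0 .
\]
For a constant state $u_0\equiv N>0$, we have $\psi_{u_0}^2\le(N/6+1/4)^{-1}$. Hence $\cJ(u_0)\to0$ as $N\to\infty$. If $T<T_0(d)$ and $N$ is large, Proposition \ref{pobs} gives $\cJ(u(T))\le\cJ(u_0)+T<\cJ(0)$ for every control. Such a state cannot even be steered close to zero. So $T^*\ge T_0(d)$.

For $0\le s\le1$ we have $\sin^2(s/2)\ge0.9\,s^2/4$. Thus $T_0(d)\ge0.9\,d^3/420\ge d^3/500$ when $d\le1$.

\medskip\noindent{\sc Step 2. Finiteness.}
By Pazoto's theorem \cite{Pazoto}, the solutions of \eqref{S} with $f=-1_\omega u$ decay exponentially in $L^2(0,L)$, uniformly for initial states in any bounded set. We first apply Corollary \ref{cuniv} with $\beta=1$. We then use this damping until $\|u\|\le\delta$, and we finish with Proposition \ref{ploc} for $\xi=1$. The total time does not depend on $u_0$, so $T^*<\infty$.

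\medskip\noindent{\sc Step 3. A comparison principle.}
We claim that, for any other configuration $L'$, $\omega'=(l_1',l_2')$,
\begin{equation}\label{comp}
T^*(L,\omega)\le T^*(L',\omega')\qquad\text{if }\ d':=L'-l_2'>d .
\end{equation}
After an arbitrarily short free evolution, we may assume that $u_0\in H_0^1(0,L)$. Let $T>T^*(L',\omega')$, and pick $l_1<\alpha<\alpha'<l_2$ with $L-\alpha<d'$.

Theorem \ref{thmA}, with control region $(\alpha',L)$, gives a solution $u^1$ on $(0,L)$ that goes from $u_0$ to $0$ in time $T$. Next, translate the second configuration to $(L-L',L)$. Its control region then lies to the left of $\alpha$. Choose an initial state in $H^1_0(L-L',L)$ that equals $u_0$ on $[\alpha,L]$, and let $u^2$ be a controlled solution that steers it to $0$ in time $T$.

Both solutions are of class $Z$, by Proposition \ref{pnl}(ii). Take a smooth $\chi$ with $\chi=1$ on $[0,\alpha]$ and $\chi=0$ on $[\alpha',L]$. By \eqref{glue}, $u=\chi u^1+(1-\chi)u^2$ solves \eqref{S} with a force in $L^2L^2$ supported in $[\alpha,\alpha']\subset\omega$. Since $u(0)=u_0$ and $u(T)=0$, this proves \eqref{comp}.

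\medskip\noindent{\sc Step 4. The upper bound $Cd^3$.}
Consider the interval $(0,4)$, the control region $(1,2)$, and a drift $\beta\in[0,1]$. Let $\delta$ be the radius given by Proposition \ref{ploc} in time $1$ for all the constant potentials $\xi=\beta$. Fix $\mu,\beta_0\in(0,1)$ and $T_1>0$ such that
\[
C_0(\mu+\mu^2+\beta_0^2)\le\delta^2/2,\qquad16C_0e^{-\mu T_1/4}\le\delta^2/2 .
\]
If $\beta\le\beta_0$, then Corollary \ref{cuniv}, Lemma \ref{ldamp} and Proposition \ref{ploc}, used in this order, steer every state to zero in time $C_1=35+T_1$. This constant is absolute.

The scaling $u(t,x)=d^{-2}U(t/d^3,x/d)$ transforms \eqref{S} on $(0,4d)$, with control region $(d,2d)$, into this problem with $\beta=d^2$. Together with \eqref{comp}, it gives
\[
T^*(L,\omega)\le T^*\big(4d,(d,2d)\big)\le C_1d^3\qquad\text{if }d^2\le\beta_0 .
\]
If $\beta_0<d^2\le1$, then \eqref{comp} gives $T^*(L,\omega)\le T^*(4,(1,2))$. By Step 2 this is a finite absolute constant, and so it is at most $Cd^3$. The proof of Theorem \ref{thmC} is complete. \qed

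\end{document}
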